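\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\tZ}{\widetilde{\mathcal{Z}}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title{Positivity for products of Demazure characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Conjectures of Polo and of Reiner--Shimozono predict that a product of two Demazure characters is a nonnegative combination of Demazure atoms, and that the corresponding tensor product of $B$-modules has a relative Schubert filtration. We decide the statement on filtrations for every simple group outside the four types $A_4,A_5,A_6,B_3$: it holds in types $A_1,A_2,A_3,B_2$ and fails in all the remaining types. We show that the coefficients of the product, divided by tensor product multiplicities, converge to intersection numbers in the $K$-theory of the flag variety. It follows that atom positivity fails already for key polynomials in nine variables. Finally, we prove a corrected statement in all types: after multiplication by $e^\rho$, the product is a nonnegative combination of Demazure characters.
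\end{abstract}

\section{Introduction}

Let $G$ be a simple, simply connected algebraic group over $\C$, with maximal torus $T$ and Weyl group $W$. Let $B\supset T$ be the Borel subgroup whose roots are the \emph{negative} roots, and put $X=G/B$. For $w\in W$, let $X_w=\overline{BwB/B}$ be the Schubert variety and $\partial X_w=X_w\setminus BwB/B$ its boundary. Write a weight as $\sigma=w\lambda$, with $\lambda$ dominant and $w$ of minimal length, and define the $B$-modules
\[
P(\sigma):=H^0(X_w,\LL(\lambda)),\qquad Q(\sigma):=\ker\big(P(\sigma)\to H^0(\partial X_w,\LL(\lambda))\big).
\]
Their characters are the \emph{Demazure character} $\kappa_\sigma$ and the \emph{Demazure atom} $a_\sigma$. Each of these two families is a $\Z$-basis of the representation ring $R(T)$. In type $A$ the $\kappa_\sigma$ are the key polynomials. A filtration of a $B$-module is called \emph{excellent} if all its layers are of the form $P(\sigma)$, and a \emph{relative Schubert filtration} if they are all of the form $Q(\sigma)$.

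We are concerned with the following two statements, of which the first implies the second.
\begin{itemize}
\item[(P)] For all weights $\sigma,\tau$, the module $P(\sigma)\otimes P(\tau)$ has a relative Schubert filtration.
\item[(RS)] For all weights $\sigma,\tau$, the product $\kappa_\sigma\kappa_\tau$ is a nonnegative combination of atoms.
\end{itemize}
Statement (P) goes back to Polo \cite{Po} (1989); see also \cite{vdK2}. Polo asks for layers $H^0(S,\LL(\lambda))$ with $S$ a union of Schubert varieties. Such a filtration can be refined to a relative Schubert filtration, so his form of the conjecture fails whenever (P) does. In type $A$, (RS) is the conjecture of Reiner and Shimozono, and Pun \cite{Pu} proved it for three variables. When one factor is a dominant character or an irreducible $G$-module, positivity is known from work of Polo and Mathieu \cite{Po,Ma}; see \cite{HLMW} for combinatorial rules in type $A$.

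Our main result is as follows.

\begin{thm}\label{first}
\begin{enumerate}[a)]
\item {\rm(P)}, and hence {\rm(RS)}, holds in types $A_1,A_2,A_3$ and $B_2$.
\item {\rm(P)} fails for every $G$ not of type $A_1,\dots,A_6,B_2$ or $B_3$.
\item {\rm(RS)} fails whenever the Dynkin diagram of $G$ contains $A_8,B_5,C_5,D_6,E_6$ or $F_4$.
\end{enumerate}
\end{thm}

We do not decide (P) in types $A_4,A_5,A_6,B_3$. We do not decide (RS) in these types, nor in types $A_7,B_4,C_3,C_4,D_4,D_5,G_2$.

We recall an announcement by Hodges and Yin (2026) of counterexamples to both conjectures in type $A$, including one in $28$ variables. We have not been able to check that reference, and we claim no priority for the failure of the conjectures in large rank. To our knowledge, the small ranks and exceptional types in Theorem \ref{first}, the positive cases $A_3$ and $B_2$, and Theorems \ref{second} and \ref{third} below are new.

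Part c) comes from a formula for the leading term of the coefficients. Write
\[
\kappa_\sigma\kappa_\tau=\sum_\zeta A(\sigma,\tau;\zeta)\,a_\zeta=\sum_\zeta K(\sigma,\tau;\zeta)\,\kappa_\zeta .
\]
Let $m_{\lambda,\mu}^\nu$ be the multiplicity of the irreducible module $V(\nu)$ in $V(\lambda)\otimes V(\mu)$. Call $(\lambda,\mu,\nu)$ \emph{interior} if $m_{\lambda,\mu}^\nu\ne0$ and it lies in the interior of the real cone spanned by all triples with nonzero multiplicity. Interior triples exist (Lemma \ref{ratio}). For $x,y,z\in W$ and general $g_1,g_2,g_3\in G$, put
\[
N(x,y,z):=g_1X_x\cap g_2X_y\cap g_3X_z .
\]
Define integers $d_{x,y}^z$ by $[\OO_{X_x}]\cdot[\OO_{X_y}]=\sum_z d_{x,y}^z[\OO_{X_z}]$ in $K(X)$, and let $w_0$ be the longest element of $W$.

\begin{thm}\label{second}
For any interior triple $(\lambda,\mu,\nu)$ and any $u,v,w\in W$,
\[
\lim_{k\to\infty}\frac{A(ku\lambda,kv\mu;kw\nu)}{m_{k\lambda,k\mu}^{k\nu}}=\chi\big(\OO_{N(u^{-1},v^{-1},w_0w^{-1})}\big),
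\qquad
\lim_{k\to\infty}\frac{K(ku\lambda,kv\mu;kw\nu)}{m_{k\lambda,k\mu}^{k\nu}}=d_{u^{-1},v^{-1}}^{w^{-1}}.
\]
\end{thm}

By Brion's theorem \cite{Br}, the second limit is either zero or of sign $(-1)^{\ell(u)+\ell(v)+\ell(w)+\ell(w_0)}$. So the leading terms of the expansion in Demazure characters alternate in sign. The first limit is negative when the intersection is a connected curve of genus at least two. In type $A$ this gives the following family, where $c_{\lambda,\mu}^\nu$ denotes a Littlewood--Richardson coefficient.

\begin{cor}\label{nine}
Let $\lambda,\mu,\nu$ be partitions with at most nine parts and $|\lambda|+|\mu|=|\nu|$, giving an interior triple for $SL_9$. As $k\to\infty$, the coefficient of the atom indexed by $k(\nu_1,\nu_2,\nu_4,\nu_3,\nu_6,\nu_5,\nu_8,\nu_7,\nu_9)$ in the product of key polynomials
\[
\kappa_{k(\lambda_2,\lambda_4,\lambda_6,\lambda_8,\lambda_9,\lambda_1,\lambda_3,\lambda_5,\lambda_7)}\cdot
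\kappa_{k(\mu_9,\mu_7,\mu_5,\mu_3,\mu_1,\mu_8,\mu_6,\mu_4,\mu_2)}
\]
is asymptotic to $-c_{k\lambda,k\mu}^{k\nu}$.
\end{cor}

A twist by the half sum $\rho$ of the positive roots restores positivity for all $G$, and in a stronger form than was conjectured.

\begin{thm}\label{third}
For all weights $\sigma,\tau$, the modules $P(\sigma)\otimes Q(\tau)\otimes\C_\rho$ and $P(\sigma)\otimes P(\tau)\otimes\C_\rho$ have excellent filtrations, and $Q(\sigma)\otimes Q(\tau)\otimes\C_\rho$ has a relative Schubert filtration. In particular, $e^\rho\kappa_\sigma\kappa_\tau$ is a nonnegative combination of Demazure characters.
\end{thm}

The method is the one by which Baldwin and Kumar \cite{BaK}, following Brion \cite{Br} and Anderson--Griffeth--Miller \cite{AGM}, determine the signs of structure constants in $K$-theory. They pair a product with the dual basis, and place the resulting intersection in a family $\ZZ$ over a space of translates. Since the boundary of a Schubert variety supports an ample divisor, a vanishing theorem applies to this family, and they then restrict to a general fibre. We take the space of translates to be the projective variety $X^3$, and we use the global cohomology of the family as well as its fibres. The global cohomology computes the coefficients of $\kappa_\sigma\kappa_\tau$, and the general fibre governs their growth. The fractional boundary divisor we use is similar to that of Anderson--Stapledon \cite{AS}.

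Sections 2 and 3 fix notation and recall van der Kallen's duality between the modules $P(\sigma)$ and $Q(\tau)$. The family $\ZZ$ is introduced in Section 4. Section 5 states our vanishing theorem (Theorem \ref{main}) and derives Theorem \ref{third} and part a) of Theorem \ref{first} from it. The vanishing theorem is proved in Section 6, and Theorem \ref{second} in Section 7. In Section 8 we construct triple intersections with nonzero higher cohomology, and in Section 9 we use them to complete the proof of Theorem \ref{first}.

\section{Notation}

Simple roots $\alpha_i$, simple reflections $s_i$ and fundamental weights $\varpi_i$ are numbered as in Bourbaki. We put $\nu^*:=-w_0\nu$. Let $h$ be the Coxeter number, so that
\begin{equation}\label{height}
1\le\langle\rho,\gamma^\vee\rangle\le h-1\quad\text{for every positive root }\gamma .
\end{equation}
All $B$-modules are rational and finite dimensional. For a $B$-module $M$, let $\LL(M)$ be the vector bundle $G\times^BM$ on $X$, and put $\LL(\lambda):=\LL(\C_\lambda)$. Thus $H^0(X,\LL(\lambda))=V(\lambda)$ for dominant $\lambda$, and $\omega_X=\LL(-2\rho)$. Since $G$ is linearly reductive,
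\begin{equation}\label{Bcoh}
H^i(B,M)=H^i(X,\LL(M))^G .
\end{equation}
The opposite Schubert varieties are $X^w:=w_0X_{w_0w}$, and $\xi_w\subset\OO_{X_w}$ is the ideal sheaf of the reduced boundary $\partial X_w$.

We use the following standard facts \cite[Chapters 2 and 3]{BK}. Schubert varieties are normal, and their scheme-theoretic intersections are reduced. For $x\le y$, the scheme $X_y\cap X^x$ is reduced and irreducible of dimension $\ell(y)-\ell(x)$. If $\lambda$ is dominant and $S$ is a union of Schubert varieties, then $H^i(S,\LL(\lambda))=0$ for $i>0$, and $V(\lambda)\to H^0(S,\LL(\lambda))$ is onto. Moreover, $H^0(X_w,\LL(\lambda))\simeq P(w\lambda)$ for every $w\in W$, of minimal length or not.

Given a reduced word $w=s_{i_1}\cdots s_{i_n}$, let $\theta:Z_w\to X_w$ be the Bott--Samelson resolution. The preimage of $\partial X_w$ is a simple normal crossings divisor $\partial Z_w=\sum_{j=1}^n\partial_jZ_w$. For any weight $\lambda$ we have $H^i(Z_w,\theta^*\LL(\lambda))=H^i(X_w,\LL(\lambda))$. Let $\gamma_j:=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$, which is a positive root.

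\begin{lem}\label{BS}
There are $B$-equivariant isomorphisms
\[
\omega_{Z_w}\simeq\OO(-\partial Z_w)\otimes\theta^*\LL(-\rho)\otimes\C_\rho,
\qquad
\OO\Big(\sum_j\langle\rho,\gamma_j^\vee\rangle\,\partial_jZ_w\Big)\simeq\theta^*\LL(-w^{-1}\rho)\otimes\C_\rho .
\]
\end{lem}

\begin{proof}
Without the $B$-action, the first isomorphism is \cite[Proposition 2.2.2]{BK}. The second is Demazure's formula \cite[\S4.2]{De},
\[
\theta^*\LL(\zeta)\simeq\OO\Big(\sum_j\langle\zeta,\beta_j^\vee\rangle\partial_jZ_w\Big),\qquad \beta_j=s_{i_n}\cdots s_{i_{j+1}}\alpha_{i_j},
\]
for $\zeta=-w^{-1}\rho$, since $w\beta_j=-\gamma_j$. Two linearizations of a line bundle on $Z_w$ differ by a character, so it is enough to compare weights at the $T$-fixed point of the open cell. Both sides of the first formula have weight $\rho-w\rho$ there, and both sides of the second have weight $0$.
\end{proof}

\section{The dual bases}

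The following theorem is due to van der Kallen \cite{vdK1}, \cite[Chapter 3]{vdK2}. It expresses the two highest weight structures on the category of $B$-modules; see also \cite{SvdK}.

\begin{thm}\label{vdk}
\begin{enumerate}[a)]
\item $H^i(B,P(\sigma)\otimes Q(\tau))$ is one-dimensional if $i=0$ and $\sigma+\tau=0$, and is zero otherwise.
\item A $B$-module $M$ has an excellent filtration if and only if $H^1(B,M\otimes Q(\tau))=0$ for all $\tau$. It has a relative Schubert filtration if and only if $H^1(B,M\otimes P(\sigma))=0$ for all $\sigma$.
\end{enumerate}
\end{thm}

Define a bilinear form on $R(T)$ by
\[
\langle\ch M,\ch M'\rangle:=\sum_i(-1)^i\dim H^i(B,M\otimes M').
\]
Part a) gives $\langle\kappa_\sigma,a_\tau\rangle=\delta_{\sigma,-\tau}$. Therefore
\begin{equation}\label{coef}
A(\sigma,\tau;\zeta)=\langle\kappa_\sigma\kappa_\tau,\kappa_{-\zeta}\rangle,\qquad
K(\sigma,\tau;\zeta)=\langle\kappa_\sigma\kappa_\tau,a_{-\zeta}\rangle .
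\end{equation}

We also need the duality in $K(X)$ (see \cite{Br}, or \cite[\S3]{BaK}): $\chi([\OO_{X^x}]\cdot[\xi_y])=\delta_{x,y}$. As $[\OO_{X_z}]=[\OO_{X^{w_0z}}]$, it gives
\begin{equation}\label{Kdual}
d_{x,y}^z=\chi\big([\OO_{X_x}]\cdot[\OO_{X_y}]\cdot[\xi_{w_0z}]\big).
\end{equation}

\section{The varieties $\ZZ$ and $\tZ$}

Fix $w_1,\dots,w_m\in W$ and a reduced word for each. Put
\[
\ZZ:=G\times^B(X_{w_1}\times\dots\times X_{w_m}),\qquad \tZ:=G\times^B(Z_{w_1}\times\dots\times Z_{w_m}).
\]
Then $\tZ$ is smooth and projective, and the natural map $\tZ\to\ZZ$ is birational. Define $p,\pi_i:\ZZ\to X$ by
\[
p[g,x_1,\dots,x_m]=gB,\qquad \pi_i[g,x_1,\dots,x_m]=gx_i,
\]
and let $\pi=(\pi_1,\dots,\pi_m):\ZZ\to X^m$. The induced maps on $\tZ$ are denoted by the same letters. For a tuple of weights $\Lambda=(\lambda_1,\dots,\lambda_m)$, let $\LL(\Lambda):=\LL(\lambda_1)\boxtimes\dots\boxtimes\LL(\lambda_m)$.

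\begin{lem}\label{fibre}
The map $(p,\pi):\ZZ\to X\times X^m$ is a closed embedding. The scheme-theoretic fibre of $\pi:\ZZ\to X^m$ over $(g_1B,\dots,g_mB)$ is identified by $p$ with $\bigcap_ig_iX_{w_i^{-1}}$. If $X_{w_m}$ is replaced by $\partial X_{w_m}$, then $X_{w_m^{-1}}$ is replaced by $\partial X_{w_m^{-1}}$.
\end{lem}

\begin{proof}
The variety $G\times^BX_w$ is the closure of the $G$-orbit of $(B,wB)$ in $X\times X$. Exchanging the two factors carries it to $G\times^BX_{w^{-1}}$, and similarly for the boundaries. Finally, $\ZZ$ is the fibre product of the $G\times^BX_{w_i}$ over the first factor.
\end{proof}

If $\Lambda$ is dominant, then the K\"unneth formula and the Leray spectral sequence for $p$ give
\begin{equation}\label{leray}
H^i(\ZZ,\pi^*\LL(\Lambda))=H^i\big(X,\LL(P(w_1\lambda_1)\otimes\dots\otimes P(w_m\lambda_m))\big).
\end{equation}

Let $\partial_{ij}\subset\tZ$ be the divisor obtained by replacing $Z_{w_i}$ with $\partial_jZ_{w_i}$, and let $\gamma_{ij}$ be the corresponding root. Put
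\[
\partial_i:=\sum_j\partial_{ij},\qquad D_i:=\sum_j\langle\rho,\gamma_{ij}^\vee\rangle\,\partial_{ij}.
\]
The divisor $\sum_i\partial_i$ has simple normal crossings. For a rational weight $\zeta$, write $p^*\zeta$ and $\pi_i^*\zeta$ for the pullbacks of the $\Q$-divisor class of $\LL(\zeta)$.

\begin{lem}\label{canonical}
On $\tZ$ we have
\[
K_{\tZ}\sim(m-2)\,p^*\rho-\sum_i(\partial_i+\pi_i^*\rho),\qquad D_i\sim p^*\rho-\pi_i^*(w_i^{-1}\rho).
\]
\end{lem}

\begin{proof}
The $B$-equivariant line bundles $\C_\zeta$ and $\theta^*\LL(\zeta)$ on the factor $Z_{w_i}$ descend to $p^*\LL(\zeta)$ and $\pi_i^*\LL(\zeta)$. Now use Lemma \ref{BS}, together with $\omega_X=\LL(-2\rho)$.
\end{proof}

\section{The vanishing theorem and its consequences}

The positive results all follow from one statement.

\begin{thm}\label{main}
Let $1\le t\le m$, let $\sigma_1,\dots,\sigma_m,\eta$ be weights, and put
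\[
M:=P(\sigma_1)\otimes\dots\otimes P(\sigma_t)\otimes Q(\sigma_{t+1})\otimes\dots\otimes Q(\sigma_m)\otimes\C_\eta .
\]
Then $H^i(X,\LL(M))=0$ for all $i>0$ in each of the following cases.
\begin{enumerate}[a)]
\item The rational weight $\eta':=\eta+\big(\frac{t}{h-1}-m+2\big)\rho$ is regular dominant.
\item $G$ has type $A_3$ or $B_2$, $t=m=3$ and $\eta=0$.
\end{enumerate}
\end{thm}

The proof is given in Section 6.

\begin{proof}[Proof of Theorem \ref{third}]
Part a) applies with $m=3$, $t=1$, $\eta=\rho$. By \eqref{Bcoh} we get
\[
H^1(B,P(\sigma)\otimes Q(\tau)\otimes Q(\zeta)\otimes\C_\rho)=0
\]
for all $\sigma,\tau,\zeta$. Theorem \ref{vdk} b) now gives the assertions about $P\otimes Q\otimes\C_\rho$ and $Q\otimes Q\otimes\C_\rho$. The case $m=t=2$, $\eta=0$ shows in the same way that $P(\tau)$ has a relative Schubert filtration. The assertion about $P\otimes P\otimes\C_\rho$ follows.
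\end{proof}

\begin{proof}[Proof of Theorem \ref{first} a)]
Take $m=t=3$ and $\eta=0$. Types $A_1$ and $A_2$ have $h<4$, so they fall under part a) of Theorem \ref{main}. Types $A_3$ and $B_2$ are part b). Conclude by \eqref{Bcoh} and Theorem \ref{vdk} b).
\end{proof}

The case $m=2$, $t=1$, $\eta=0$ gives the following corollary, by induction on the length of the filtration.

\begin{cor}\label{obstruction}
If $M$ has a relative Schubert filtration, then $H^i(X,\LL(M\otimes P(\sigma)))=0$ for all $\sigma$ and all $i>0$.
\end{cor}

\section{Proof of Theorem \ref{main}}

We use the following form of the Kawamata--Viehweg theorem, due to Koll\'ar \cite[Theorem 10.19]{Ko}.

\begin{thm}\label{kollar}
Let $f:Y\to Y'$ be a surjective morphism of projective varieties, with $Y$ smooth. Let $\MM$ be a line bundle numerically equivalent to $K_Y+\Delta+f^*H$. Here $H$ is an ample $\Q$-divisor on $Y'$, and $\Delta$ is a $\Q$-divisor with simple normal crossings support and coefficients in $[0,1)$. Then every $R^jf_*\MM$ is torsion free, and $H^i(Y',R^jf_*\MM)=0$ for $i>0$.
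\end{thm}

In particular, by the Leray spectral sequence:
\begin{equation}\label{generic}
\text{if $\MM$ has no higher cohomology on a general fibre of $f$, then it has none on $Y$.}
\end{equation}

Part b) also needs an elementary lemma.

\begin{lem}\label{rational}
Let $G$ be $SL_4$ or $Sp_4$. Every irreducible component of an arbitrary intersection of translates of Schubert varieties in $X$, with its reduced structure, is rational.
\end{lem}

\begin{proof}
By Deodhar's criterion \cite{Deo}, a Schubert variety in $X$ is the intersection of the preimages of its images in the spaces $G/P$, with $P$ maximal. For $SL_4$ these spaces are $\PP^3$, its dual, and the quadric $Gr(2,4)\subset\PP^5$. Their Schubert varieties are set-theoretically linear sections. So the intersection in question is the set of flags
\[
\{F_1\subset F_2\subset F_3:\ F_1\subset E,\ F_2\in S,\ E'\subset F_3\},
\]
where $E,E'\subset\C^4$ are subspaces and $S$ is a linear section of $Gr(2,4)$.

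Stratify $S$ by $\dim(F_2\cap E)$ and $\dim(F_2\cap E')$. A lower bound on either dimension is a Schubert condition. Hence each stratum is open in a linear section of a quadric, and its components are rational. Over a stratum, the set above is either empty or a fibre product of two projectivized vector bundles. It is therefore a finite union of irreducible, locally closed, rational subsets. Each of its components contains one of these as a dense subset.

For $Sp_4$, omit $F_3$ and note that the Lagrangian Grassmannian is a hyperplane section of $Gr(2,4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\sigma_i=w_i\lambda_i$ with $\lambda_i$ dominant. Choose $w_i$ of \emph{maximal} length for $i\le t$, and of \emph{minimal} length for $i>t$. On the corresponding variety $\tZ$, consider
\[
\MM:=p^*\LL(\eta)\otimes\pi^*\LL(\lambda_1,\dots,\lambda_m)\otimes\OO\Big(-\sum_{i>t}\partial_i\Big).
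\]

We first identify its cohomology. For $i\le t$, the bundle $\theta^*\LL(\lambda_i)$ on $Z_{w_i}$ has space of sections $P(\sigma_i)$ and no higher cohomology. For $i>t$, the bundle $\theta^*\LL(\lambda_i)(-\partial Z_{w_i})$ has space of sections $Q(\sigma_i)$. By Lemma \ref{BS} it is isomorphic to $\omega_{Z_{w_i}}\otimes\theta^*\LL(\lambda_i+\rho)$, so it has no higher cohomology, by \eqref{generic} applied to $\theta$. Thus $Rp_*\MM=\LL(M)$. We must show that $\MM$ has no higher cohomology on $\tZ$.

Put
\[
\Delta:=\sum_{i\le t}\Big(\partial_i-\frac{1}{h-1}D_i\Big).
\]
By \eqref{height}, the coefficients of $\Delta$ lie in $[0,1)$. Lemma \ref{canonical} gives
\begin{equation}\label{decomp}
\MM-K_{\tZ}-\Delta\ \sim_\Q\ p^*\eta'+\sum_i\pi_i^*\lambda_i',
\qquad
\lambda_i':=\begin{cases}\lambda_i+\rho-\frac{1}{h-1}w_i^{-1}\rho&\text{if }i\le t,\\[2pt] \lambda_i+\rho&\text{if }i>t.\end{cases}
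\end{equation}

Every $\lambda_i'$ is regular dominant. This is clear for $i>t$. For $i\le t$ and a simple root $\alpha$,
\[
\langle\lambda_i',\alpha^\vee\rangle=\langle\lambda_i,\alpha^\vee\rangle+1-\frac{\langle\rho,w_i\alpha^\vee\rangle}{h-1}.
\]
If $w_i\alpha<0$, this is positive. If $w_i\alpha>0$, then $\langle\lambda_i,\alpha^\vee\rangle\ge1$ by the maximality of $w_i$, and the expression is positive by \eqref{height}.

In case a), the right side of \eqref{decomp} is the pullback of an ample class under $(p,\pi)$. This map is birational onto its image, so \eqref{generic} applies.

In case b) we have $h=4$, so $\eta'=0$. The right side of \eqref{decomp} is then the pullback of an ample class under $\pi:\tZ\to\pi(\tZ)$. Let $F$ be a general fibre of this map. It is smooth, and $\MM|_F$ is trivial. Let $U\subset\tZ$ be a dense open set on which $\tZ\to\ZZ$ is an open embedding. For dimension reasons, each component of $F$ meets $U$. Each component is thus birational to a component of a fibre of $\ZZ\to X^3$, which is rational by Lemmas \ref{fibre} and \ref{rational}. Hence $H^i(F,\OO_F)=0$ for $i>0$, and \eqref{generic} applies again.
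\end{proof}

\section{Proof of Theorem \ref{second}}

For a triple of dominant weights $\Lambda$, let $m(\Lambda):=\dim H^0(X^3,\LL(\Lambda))^G$, so that $m_{\lambda,\mu}^\nu=m(\lambda,\mu,\nu^*)$. Let $\Gamma$ be the set of $\Lambda$ with $m(\Lambda)\ne0$. Multiplication by a nonzero invariant section is injective. Hence $\Gamma$ is a semigroup, and
\begin{equation}\label{monotone}
m(\Lambda+\Lambda')\ge m(\Lambda)\quad\text{for $\Lambda$ dominant and }\Lambda'\in\Gamma .
\end{equation}
Let $\widehat\Gamma$ be the group of triples of weights whose sum lies in the root lattice.

\begin{lem}\label{ratio}
The semigroup $\Gamma$ generates the group $\widehat\Gamma$. In particular, the cone spanned by $\Gamma$ has nonempty interior. If $\Lambda\in\Gamma$ lies in this interior and $\Theta\in\widehat\Gamma$, then
\[
\lim_{k\to\infty}\frac{m(k\Lambda+\Theta)}{m(k\Lambda)}=1 .
\]
\end{lem}

\begin{proof}
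Clearly $\Gamma\subset\widehat\Gamma$. The semigroup $\Gamma$ contains $(\lambda,0,\lambda^*)$ and $(0,\lambda,\lambda^*)$ for dominant $\lambda$. It also contains $(\varpi_i,\varpi_i,(2\varpi_i-\alpha_i)^*)$, since $2\varpi_i-\alpha_i$ is the highest weight of $\wedge^2V(\varpi_i)$. These triples generate $\widehat\Gamma$.

Write $\Theta=\Theta'-\Theta''$ with $\Theta',\Theta''\in\Gamma$. For large $a$, the triple $a\Lambda-\Theta'-\Theta''$ lies in the cone, so its product with some integer $b\ge1$ lies in $\Gamma$. Put $j=ab$. Adding $(b-1)(\Theta'+\Theta'')$, and then $2\Theta'$ or $2\Theta''$, we find $j\Lambda\pm\Theta\in\Gamma$. By \eqref{monotone}, for $k\ge j$,
\[
m((k-j)\Lambda)\le m(k\Lambda+\Theta)\le m((k+j)\Lambda).
\]
The function $k\mapsto m(k\Lambda)$ is the Hilbert function of a finitely generated graded algebra, so it is a quasi-polynomial for large $k$. It is positive and nondecreasing, so all its constituents have the same leading term. The limit follows.
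\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Put $\Lambda=(\lambda,\mu,\nu^*)$ and $z=ww_0$, so that $-w\nu=z\nu^*$. Being interior, $\Lambda$ is regular dominant. Let $\ZZ$ be attached to $(u,v,z)$, and let
\[
\partial\ZZ:=G\times^B(X_u\times X_v\times\partial X_z).
\]
For a $G$-equivariant coherent sheaf $\mathcal F$ on $\ZZ$, put
\[
c_k(\mathcal F):=\sum_i(-1)^i\dim H^i(\ZZ,\mathcal F\otimes\pi^*\LL(k\Lambda))^G .
\]
By \eqref{Bcoh}, \eqref{coef} and \eqref{leray}, together with the analogue of \eqref{leray} for $\partial\ZZ$, we have for $k\ge1$
\[
A(ku\lambda,kv\mu;kw\nu)=c_k(\OO_\ZZ),\qquad K(ku\lambda,kv\mu;kw\nu)=c_k(\OO_\ZZ)-c_k(\OO_{\partial\ZZ}).
\]

Let $\mathcal F$ be $\OO_\ZZ$ or $\OO_{\partial\ZZ}$. Since $G$ is simply connected, $K_G(X\times Y)=R(T)\otimes_{R(G)}K_G(Y)$ for any $G$-variety $Y$ \cite[Theorem 6.1.22]{CG}. So $K_G(X^3)$ is spanned over $\Z$ by the classes $[\LL(\Theta)]$, and we can write
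\[
\sum_i(-1)^i[R^i\pi_*\mathcal F]=\sum_\Theta n_\Theta[\LL(\Theta)],
\]
a finite sum with $n_\Theta\in\Z$. The centre of $G$ acts trivially on $X^3$, so $K_G(X^3)$ is graded by its characters. The left side has degree zero. Taking the components of degree zero, we may assume that every $\Theta$ in the sum lies in $\widehat\Gamma$.

For large $k$, all the triples $k\Lambda+\Theta$ are dominant, and the projection formula gives
\[
c_k(\mathcal F)=\sum_\Theta n_\Theta\,m(k\Lambda+\Theta).
\]
By Lemma \ref{ratio}, $c_k(\mathcal F)/m(k\Lambda)$ tends to $\sum_\Theta n_\Theta$, which is the rank of the class above. By generic flatness and base change, this rank is the Euler characteristic of $\mathcal F$ on a general fibre of $\pi$.

For $\mathcal F=\OO_\ZZ$, Lemma \ref{fibre} now gives the first formula, because $z^{-1}=w_0w^{-1}$. General translates of closed subschemes of $X$ are Tor-independent \cite{MS}. So the second limit equals
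\[
\chi\Big([\OO_{X_{u^{-1}}}]\cdot[\OO_{X_{v^{-1}}}]\cdot\big([\OO_{X_{z^{-1}}}]-[\OO_{\partial X_{z^{-1}}}]\big)\Big),
\]
and this is $d_{u^{-1},v^{-1}}^{w^{-1}}$ by \eqref{Kdual}.
\end{proof}

\section{Triple intersections with higher cohomology}

Call a set $I$ of nodes of the Dynkin diagram \emph{independent} if no two of them are adjacent, and in that case put $s_I:=\prod_{i\in I}s_i$. The variety $X^{s_I}$ is the scheme-theoretic intersection of the divisors $X^{s_i}$, $i\in I$. It is thus the zero scheme of a section of $\bigoplus_{i\in I}\LL(\varpi_i)$, and it has codimension $|I|$.

Both constructions below produce $N$ as the zero scheme of a section of a vector bundle $\mathcal E$ on a smooth variety $Y$. By Kleiman's theorem, $N$ is empty or of the expected codimension. The Koszul complex therefore resolves $\OO_N$, and there is a spectral sequence
\begin{equation}\label{koszul}
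E_1^{-a,b}=H^b(Y,\wedge^a\mathcal E^*)\ \Longrightarrow\ H^{b-a}(N,\OO_N).
\end{equation}

\begin{prop}\label{curves}
Let $I,J$ be nonempty independent sets with $|J|=|I|+1$, and let $x\in W$. For $I'\subset I$ and $j\in J$, put
\[
a_{ij}:=\langle x\varpi_i,\alpha_j^\vee\rangle,\qquad a_{I',j}:=\sum_{i\in I'}a_{ij}.
\]
Assume that $a_{I,j}\ge2$ for every $j\in J$. Assume also that for each nonempty proper subset $I'\subset I$ there is a $j\in J$ with $a_{I',j}=1$. Then $N=N(s_Jx,\,w_0x,\,w_0s_I)$ is a curve with
\[
\dim H^0(N,\OO_N)=1,\qquad \dim H^1(N,\OO_N)=g:=\prod_{j\in J}(a_{I,j}-1).
\]
\end{prop}

\begin{proof}
Pairs of opposite Borel subgroups form a dense $G$-orbit. So we may take $N=Y\cap g'X^{s_I}$, where $Y=X_{s_Jx}\cap X^x$ and $g'\in G$ is general.

Since $a_{I,j}>0$, the roots $x^{-1}\alpha_j$ are positive, and $\ell(s_Jx)=\ell(x)+|J|$. Let $L$ be the subgroup generated by the root subgroups for $\pm\alpha_j$, $j\in J$. The orbit $L\cdot xB$ is isomorphic to $(\PP^1)^J$. The orbit of $s_JxB$ under $L\cap B$ is dense in it, and so is the orbit of $xB$ under the opposite Borel subgroup of $L$. Hence $L\cdot xB\subset Y$, and equality holds by dimension.

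The restriction of $\LL(\varpi_i)$ to $Y=(\PP^1)^J$ has multidegree $(a_{ij})_{j\in J}$. Apply \eqref{koszul} with $\mathcal E=\bigoplus_{i\in I}\LL(\varpi_i)|_Y$. The summand of the Koszul complex indexed by $I'\subset I$ has multidegree $(-a_{I',j})_j$. If $I'$ is nonempty and proper, this summand has a factor $\OO_{\PP^1}(-1)$, so it has no cohomology. The only nonzero terms are $E_1^{0,0}=\C$ and $E_1^{-|I|,|J|}$, which has dimension $g$. No differential joins them.
\end{proof}

The following table lists data satisfying these hypotheses. The vectors are $(a_{ij})_{j\in J}$, one for each $i\in I$. Except in type $E_6$, the element $x$ is a signed permutation of the Bourbaki coordinates in one-line notation: an entry $b$ or $\bar b$ in position $a$ means that $x\varepsilon_a=\varepsilon_b$ or $-\varepsilon_b$.
\[
\begin{array}{c|c|c|c|l|c}
\text{type}&I&J&x&(a_{ij})&g\\\hline
A_7&2,4,6&1,3,5,7&1\,3\,5\,7\,2\,4\,6\,8&(1,1,0,0),\ (1,1,1,1),\ (0,0,1,1)&1\\
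B_4&3&1,4&1\,\bar2\,4\,3&(2,2)&1\\\hline
A_8&3,5,7&1,3,5,7&1\,3\,5\,7\,9\,2\,4\,6\,8&(1,1,1,0),\ (1,1,1,1),\ (0,0,1,1)&2\\
B_5&2,4&1,3,5&1\,3\,\bar4\,5\,2&(1,1,0),\ (1,2,2)&2\\
C_5&3,5&1,3,5&1\,3\,5\,\bar2\,\bar4&(1,1,1),\ (2,2,1)&4\\
D_6&2,4&1,5,6&1\,5\,\bar2\,3\,4\,\bar6&(1,1,1),\ (2,1,1)&2\\
F_4&2&1,3&4\,2\,\bar3\,1&(2,4)&3\\
E_6&3,5&2,3,5&(s_1s_4s_6s_2s_3s_5)^2&(1,1,2),\ (1,2,1)&4
\end{array}
\]
In the classical rows, $\varpi_i=\varepsilon_1+\dots+\varepsilon_i$ for all $i\in I$. In type $F_4$, we have $\varpi_2=2\varepsilon_1+\varepsilon_2+\varepsilon_3$, $\alpha_1^\vee=\varepsilon_2-\varepsilon_3$ and $\alpha_3^\vee=2\varepsilon_4$. In type $E_6$, applying $s_2s_3s_5$ and $s_1s_4s_6$ alternately to $\varpi_3$ gives the Dynkin labels
\[
(1,0,-1,1,0,0),\quad(-1,1,1,-1,1,0),\quad(0,-1,-1,2,-1,1),\quad(0,1,1,-2,2,-1).
\]
The computation for $\varpi_5$ follows by the diagram symmetry.

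The number $a_{ij}$ is the coefficient of $\alpha_i^\vee$ in $x^{-1}\alpha_j^\vee$. Hence each row applies unchanged to any $G$ whose diagram contains the given one.

\begin{prop}\label{surfaces}
Suppose that the diagram of $G$ has a subdiagram $D$ of type $G_2$, $C_3$ or $D_4$. Let $j\in D$ be the short node in the first case and the middle node in the other two. Put $I=D\setminus\{j\}$, and let $w_D$ be the longest element of the Weyl group of $D$. Then $N=N(w_Ds_I,\,w_0s_I,\,w_0s_I)$ satisfies $H^2(N,\OO_N)\ne0$.
\end{prop}

\begin{proof}
The variety $Y=X_{w_D}$ is the flag variety of type $D$, and $X_{w_Ds_I}\subset Y$ is the zero scheme of a section of $\bigoplus_{i\in I}\LL(\varpi_i)$. So we may apply \eqref{koszul} with $\mathcal E=\bigoplus_{i\in I}\LL(\varpi_i)^{\oplus3}|_Y$.

The Koszul complex is a sum of line bundles $\LL(-\mu)$ with $\mu=\sum_{i\in I}c_i\varpi_i$ and $0\le c_i\le3$. By Bott's theorem, such a bundle has no cohomology on $Y$ if $\rho-\mu$ vanishes on a coroot of $D$. This happens
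\begin{itemize}
\item on $\alpha_i^\vee$, if $c_i=1$;
\item on $\alpha_i^\vee+\alpha_j^\vee$, if $c_i=2$;
\item on $\alpha_i^\vee+\alpha_j^\vee+\alpha_{i'}^\vee$, if $c_i=3$ and $c_{i'}=0$.
\end{itemize}
Only $\mu=0$ and $\mu=3\sum_i\varpi_i$ remain.

In all three cases $\langle\alpha_j,\alpha_i^\vee\rangle=-1$ for every $i\in I$. So for the second value of $\mu$, the weight $\rho-\mu$ agrees with $-s_j\rho$ on the coroots of $D$. By Bott's theorem, $\LL(-\mu)$ then has one-dimensional cohomology, in degree $\dim Y-1$. Its total degree in \eqref{koszul} is $\dim Y-1-3|I|$. This is $6-1-3$, $9-1-6$ or $12-1-9$, hence $2$ in each case. The only other nonzero term has total degree $0$, so $H^2(N,\OO_N)\simeq\C$.
\end{proof}

\section{Proof of parts b) and c) of Theorem \ref{first}}

\begin{proof}[Proof of part b)]
If $G$ is not of type $A_1,\dots,A_6,B_2$ or $B_3$, its diagram contains $A_7$, $B_4$, $C_3$, $D_4$ or $G_2$. By Propositions \ref{curves} and \ref{surfaces}, there are $w_1,w_2,w_3\in W$ and $i>0$ such that $N=N(w_1^{-1},w_2^{-1},w_3^{-1})$ has $H^i(N,\OO_N)\neq0$.

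Let $\ZZ$ be attached to $(w_1,w_2,w_3)$. By Lemma \ref{fibre} and generic base change, $R^i\pi_*\OO_\ZZ\ne0$. Take $\Lambda=(k\rho,k\rho,k\rho)$ with $k$ large. Serre's theorems give
\[
H^i(\ZZ,\pi^*\LL(\Lambda))=H^0(X^3,R^i\pi_*\OO_\ZZ\otimes\LL(\Lambda))\ne0 .
\]
By \eqref{leray} and Corollary \ref{obstruction}, the module $P(kw_1\rho)\otimes P(kw_2\rho)$ has no relative Schubert filtration.
\end{proof}

\begin{proof}[Proof of part c) and of Corollary \ref{nine}]
Take the appropriate one of the last six rows of the table. Define $u,v,w$ by
\[
u^{-1}=s_Jx,\qquad v^{-1}=w_0x,\qquad w=s_I .
\]
By Theorem \ref{second} and Proposition \ref{curves}, for any interior triple $(\lambda,\mu,\nu)$,
\[
\lim_{k\to\infty}\frac{A(ku\lambda,kv\mu;kw\nu)}{m_{k\lambda,k\mu}^{k\nu}}=1-g<0 .
\]
So the coefficient is negative for all large $k$, which proves part c).

In type $A_8$ we have $g=2$, $u^{-1}=246891357$, $v^{-1}=975318642$ and $w=s_3s_5s_7$. Key polynomials and atoms are homogeneous, so their expansions may be read off from the characters of the maximal torus of $SL_9$. This gives Corollary \ref{nine}.
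\end{proof}

\begin{exmp}
For $G_2$, a small module already violates (P). Let $i$ be the long node, so that $V(\varpi_i)=\mathfrak g$. Let $M=\mathfrak g/\mathfrak g_{-\varpi_i}$, of dimension $13$. Since $X_{w_0s_i}$ is the divisor of a lowest weight section of $\LL(\varpi_i)$, we have $M=P(w_0s_i\varpi_i)$.

The bundle $\LL(M^{\otimes3})$ is resolved by the third tensor power of the complex $\LL(-\varpi_i)\to\mathfrak g\otimes\OO_X$. The computation in Proposition \ref{surfaces} gives $H^2(X,\LL(M^{\otimes3}))\simeq\C$. By Corollary \ref{obstruction}, $M\otimes M$ has no relative Schubert filtration.
\end{exmp}

\end{document}
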